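# Hartogs extension in all dimensions: Ivashkovich's conjecture and the manifolds that carry a spherical shell

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ivashkovich's conjecture on extending meromorphic maps from $k$-concave Hartogs figures into spaces with a $dd^c$-closed positive $(k,k)$-form. We deduce that a meromorphic map from the complement of a compact set in a Stein manifold into an arbitrary compact complex manifold of the same dimension extends outside a finite set. If a singularity actually occurs, then the target has virtually cyclic fundamental group and is the orbit space of a holomorphic contraction, as Hopf and Kato manifolds are.

## 1. Introduction

Let $n,k\ge1$ and $0<r<1$, and let $U_0\subset\Delta^n$ be open and non-empty. Put
$$H_n^k=(U_0\times\Delta^k)\cup\big(\Delta^n\times(\Delta^k\setminus\bar\Delta_r^k)\big).$$

Complex spaces are reduced and countable at infinity, and $\omega$ denotes a Hermitian form on the target $X$. Inequalities between $(j,j)$-forms are tested by pulling back to $j$-dimensional manifolds. A smooth $(k,k)$-form $\Omega$ is *strictly positive* if locally $\Omega\ge c\,\omega^k$ with $c>0$.

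The space $X$ is *disk-convex in dimension $k$* if the meromorphic maps $\bar\Delta^k\dashrightarrow X$ that send $\partial\Delta^k$ into a given compact set all have their images in one compact set. Every compact space has this property.

### Previous results

Meromorphic maps into compact Kähler manifolds have the Hartogs extension property, by Siu [Si] and Ivashkovich [I1]. For general compact targets a whole sphere can be a natural boundary (Kato [K2]).

Ivashkovich conjectured [I3, §3.1] that if $X$ is disk-convex in dimension $k$ and has a strictly positive $dd^c$-closed $(k,k)$-form, then maps $H_n^k\dashrightarrow X$ extend outside a closed $(n-1)$-polar set of zero $(2n-1)$-measure. He also conjectured that transversal spheres around this set have homologically non-trivial images, called *spherical shells*. By Gauduchon [Ga], the hypothesis holds for every compact manifold of dimension $k+1$. The following cases were known.

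* The case $k=1$ is the main theorem of [I3].
* The case $k=2$, $n=1$, including maps between threefolds, is due to Ivashkovich and Shiffman [IS]. In higher dimensions they treat equidimensional holomorphic maps with zero-dimensional fibres.
* Stein and Chazal [Cz] removed compact singularities when the target has smaller dimension than the source.

The general equidimensional problem, and already the case $n=k=2$, are listed as open in [I4, Questions 3.1 and 3.2]. The recent criteria of Neji [Ne] assume finiteness of a volume.

### Results

If $p:N\to O$ resolves a meromorphic map $f:O\dashrightarrow X$ and $g=f\circ p$, then $f$ acts on homology by $f_*=g_*p^!$. For a sphere $\Sigma$, the class $f_*[\Sigma]$ is that of $g(p^{-1}\Sigma')$, where $\Sigma'$ is a small translate transverse to $p$. This is the usual image when $f$ is holomorphic near $\Sigma$. Closed smooth forms define cohomology classes on singular spaces too [BH].

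**Theorem A.** *Let $X$ be a complex space, disk-convex in dimension $k$, with a strictly positive $(k,k)$-form $\Omega$ such that $dd^c\Omega\le0$. Let $f:H_n^k\dashrightarrow X$ be meromorphic.*

1. *The map $f$ extends meromorphically to $\Delta^{n+k}\setminus A$, where $A$ is closed, pluripolar and of Hausdorff dimension at most $2n-2$.*

*Take $A$ minimal and assume that $dd^c\Omega=0$.*

2. *Let $B\Subset\Delta^{n+k}$ be a ball in a complex affine $(k+1)$-plane, with $B\cap A\ne\emptyset$ and $\partial B\cap A=\emptyset$. Then $\langle d^c\Omega,f_*[\partial B]\rangle<0$. In particular $f_*[\partial B]\neq0$.*
3. *If the periods of $d^c\Omega$ form a discrete subgroup of $\mathbb R$, then $A$ is empty or analytic of pure codimension $k+1$. If they vanish, for instance if $d\Omega=0$, then $A$ is empty.*

Almost all slices of a pluripolar set are pluripolar, so parts 1 and 2 prove the conjecture. The next two theorems need no metric hypothesis.

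**Theorem B.** *Let $X$ be any compact connected complex manifold.*

1. *If $\dim X\le k+1$, every meromorphic map $H_n^k\dashrightarrow X$ extends to the complement in $\Delta^{n+k}$ of an analytic set of pure codimension $k+1$.*
2. *Let $M$ be a connected Stein manifold with $\dim M\ge\max(2,\dim X)$, and let $K\subset M$ be compact with connected complement. Every meromorphic map $M\setminus K\dashrightarrow X$ extends to the complement of a finite set.*

**Theorem C.** *Suppose that a non-removable singularity occurs in Theorem B. Then $\dim X=k+1$, respectively $\dim X=\dim M$, and the following hold.*

1. *The group $\pi_1(X)$ has a finite normal subgroup with quotient $\mathbb Z$.*
2. *$H^0(X,(T^*X)^{\otimes j})=0$ for all $j\ge1$. In particular $X$ has Kodaira dimension $-\infty$.*
3. *The manifold $X$ is the orbit space of a contraction, in the following sense. There are an irreducible Stein space $V$ with $\dim V=\dim X$, a holomorphic map $F:V\to V$ whose iterates converge uniformly to a fixed point $o$, and a dominant meromorphic map $\kappa:V\setminus\{o\}\dashrightarrow X$ such that, for very general $v$ and $v'$,*
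$$\kappa(v)=\kappa(v')\iff F^i(v)=F^j(v')\ \text{ for some } i,j\ge0 .$$

Here "very general" means outside a fixed countable union of nowhere dense analytic sets. We do not decide whether $A$ is analytic in Theorem A when $\dim X>k+1$ and the periods are dense. That question is not part of the conjecture.

### Method and tools

The strategy of studying volumes of slices together with a cycle space comes from [I3]. Three ingredients are new.

* For $k\ge3$ the indeterminacy set cannot be kept off the boundaries of the slices. In §2 we construct finite-dimensional families of cycles that allow this, using Barlet's traces [Ba] and a residue formula in the spirit of Angéniol [An].
* Lemma 3.1 shows that $\Omega$ alone controls the whole volume of a slice.
* In §5 we twist the Gauduchon form on the universal cover so that its $dd^c$ is strictly negative. This forces the lifted map to have finite degree.

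We use resolution of singularities and the following classical facts. See [Ch] for (F1), (F3) and (F4).

**(F1)** A holomorphic map on a manifold sends the set where its rank is less than $d$ into a countable union of submanifolds of dimension less than $d$.

**(F2)** Locally pluripolar subsets of $\mathbb C^d$ are pluripolar and have Hausdorff dimension at most $2d-2$. Closed ones do not disconnect domains, and they are removable for plurisubharmonic (psh) functions that are bounded above.

**(F3)** (Bishop) A sequence of effective $k$-cycles of locally bounded volume has a subsequence converging, as currents, to a cycle. Convergence as currents implies local Hausdorff convergence of the supports.

**(F4)** Let $Z$ be analytic of pure dimension $d$ outside a closed set $E$. Then $\bar Z$ is analytic if $\mathcal H^{2d-1}(E)=0$ [Sh]. It is also analytic if $E$ is complete pluripolar and $Z$ has locally finite volume near $E$ (Bishop, El Mir [EM]).

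**(F5)** (Oka–Nishino [Ni, Sa]) A closed pseudoconcave subset of $\Delta^{n-1}\times\Delta$ that is proper over $\Delta^{n-1}$, with almost all fibres finite, is an analytic hypersurface.

## 2. A continuity principle

### Configurations

Put $m=n+k$. A *configuration* consists of:

* a connected complex $m$-manifold $M$ and a holomorphic map $h$ of generic rank $n$ from $M$ into a domain $D\subset\mathbb C^n$;
* a smooth strictly psh function $\rho$ on $M$ such that $h$ is proper on $\{\rho\le4\}$;
* a meromorphic map $f:\{\rho>-1\}\dashrightarrow X$.

Write $M_U=h^{-1}(U)\cap\{\rho<4\}$ and $M_s=M_{\{s\}}$. These sets may be empty. To *extend $f$ over $U$* means to extend its restriction to $M_U\cap\{\rho>0\}$ meromorphically to $M_U$.

By the maximum principle, every component of $M_s$, and of $M_s\cap\{\rho>0\}$, meets $\{\rho>1\}$. So extensions are unique. Let $W$ be the largest open set over which $f$ extends, let $G\subset M_W\times X$ be the graph of the extension, and put $P=D\setminus W$. We will use the condition

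**(C)** for every compact $Q\subset M$, the set $G\cap(Q\times X)$ is relatively compact in $M\times X$.

Let $p:N\to\{\rho>-1\}$ resolve $f$, with exceptional set $J$, and put $N_s=(hp)^{-1}(s)$. Call $s\in D$ *regular* if:

* $h$ is a submersion along $h^{-1}(s)\cap\{\rho\le4\}$;
* at the points of $N_s$ over $\{0\le\rho\le4\}$, the map $hp$ is a submersion and $\dim(N_s\cap J)<k$.

By properness and (F1), the other values form a closed pluripolar set $P_0$. **In this section we replace $D$ by $D\setminus P_0$.**

Put $Y=M_D\times X$ and regard $h$ and $\rho$ as functions on $Y$. Let $G^0$ be the graph of $f$ over $\{0<\rho<4\}$. Its fibre $G^0_s$ is the graph of a meromorphic map $f_s$. The current $[G_s^0]$ is the image of $[N_s]$, so it depends continuously on $s$.

Let $E\supset W$ be the set of $s$ for which $f_s$ extends to $M_s$. For $s\in E$ let $\Gamma_s$ be the graph of this extension. Remmert's proper mapping theorem and the identity principle give the following criterion.

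**(∗)** Suppose that an analytic subset of $M_U\times X$ is proper over $M_U$ and equals $G^0$ over $\{\rho>1\}$. Then its components meeting $\{\rho>1\}$ form the graph of an extension of $f$ over $U$. The same holds on a single fibre $M_s$.

### Finite-dimensional families

Fix a compact set $X_0\subset X$. Let $\mathcal C$ be the set of pairs $(s,Z)$, where $Z$ is an effective $k$-cycle in $Y\cap h^{-1}(s)$ that equals $[G_s^0]$ over $\{\rho>0\}$ and lies in $M\times X_0$ over $\{\rho\le0\}$. With the topology of currents, $\mathcal C$ is separable and metrizable.

**Proposition 2.1.** *Each $(s_0,Z_0)\in\mathcal C$ has a neighbourhood $\mathcal U$ for which there are a finite-dimensional complex space $S$, a compact set $S_0\subset S$, a holomorphic map $\sigma:S\to D$, and an analytic set $\mathcal Z\subset S\times Y$, proper over $S\times M_D$, such that:*

1. *each fibre $\mathcal Z_\xi$ has dimension at most $k$, lies in $h^{-1}(\sigma(\xi))$, and equals $G^0_{\sigma(\xi)}$ over $\{\rho>1\}$;*
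2. *for each $(s,Z)\in\mathcal U$ there is $\xi\in S_0$ with $\sigma(\xi)=s$ and $\mathcal Z_\xi=|Z|$.*

*Proof.* **Step 1: coordinates for cycles.** We use charts of the following kind. An open part of $Y$ is embedded as a closed analytic subset of a neighbourhood of a closed polydisc
$$\bar T\times\bar T^*\subset\mathbb C^k_t\times\mathbb C^q_w,\qquad q\geq 1,$$
and $|Z_0|$ misses $\bar T\times\partial T^*$. The chart $V$ is the part of $Y$ in $T\times T^*$.

Choose finitely many such charts $V_\alpha$, and open sets $V'_\alpha\Subset V_\alpha$ that cover the compact set $K_0=|Z_0|\cap\{\rho\le2\}$. Take the charts so small that each closure lies in $\{\rho<1\}$ or in $\{\rho>0\}$. Call the latter charts *outer*.

In one chart, a cycle $Z$ near $Z_0$ is a branched cover of fixed degree $d$ over a neighbourhood of $\bar T$. Let $w_1(t),\dots,w_d(t)$ be its sheets, repeated with multiplicity. For a holomorphic $k$-form $\eta$, the current
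$$t_*([Z]\wedge\eta)=\operatorname{Tr}_Z(\eta)\,dt$$
is $\bar\partial$-closed. So $\operatorname{Tr}_Z(\eta)$ is holomorphic, and it depends continuously on $Z$, uniformly on $\bar T$. With $y=(t,w)$, put
$$x_\alpha(Z)=\big(\operatorname{Tr}_Z(w^\nu\,dy_I)\big)_{|\nu|\le qd,\ |I|=k}.$$
We view $x(Z)=(x_\alpha(Z))_\alpha$ as a point of a Hilbert space $\mathcal H$, a finite sum of Bergman spaces $A^2(T_\alpha)$. Put $\xi_0=(s_0,x(Z_0))$.

For a linear form $\lambda$ on $\mathbb C^q$ put $Q_\lambda=\prod_j\lambda(w-w_j(t))$. The common zero set of the $Q_\lambda$ is $|Z|$. The entries $\operatorname{Tr}_Z(w^\nu dt)$ are the power sums of the sheets. By Newton's formulas, $Q_\lambda$ is therefore a fixed polynomial in $w$ and $x_\alpha(Z)(t)$. In particular it is defined for every $x\in\mathcal H$.

**Step 2: every local trace is holomorphic in $(s,x)$.** Let $y_0\in|Z_0|$. Let $\ell:(Y,y_0)\to(\mathbb C^k,\tau_0)$ be a holomorphic germ that is finite on $|Z_0|$, and let $\eta$ be a germ of holomorphic $k$-form. We claim that there is a bounded holomorphic function $\Phi$ near $(\xi_0,\tau_0)$ such that
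$$\ell_*([Z]\wedge\eta)=\Phi(s,x(Z),\tau)\,d\tau \tag{2.1}$$
for all $(s,Z)$ near $(s_0,Z_0)$. Only the part of $Z$ near $y_0$ is used on the left.

If $\rho(y_0)>0$, then $(h,\ell)$ is finite on $G^0$ near $y_0$. The trace of $dh_1\wedge\dots\wedge dh_n\wedge\eta$ under this map gives $\Phi$, as a function of $(s,\tau)$ alone.

Otherwise $y_0$ lies in one of our charts. Extend $\ell$ and $\eta=\sum\eta_Idy_I$ to its ambient space. The germ $\ell^{-1}(\tau_0)$ meets $|Z_0|$ only at $y_0$, so it has dimension $q$. For generic $\lambda$, the function $Q_\lambda$ of $Z_0$ does not vanish identically on a given irreducible germ not contained in $|Z_0|$. We can thus choose independent forms $\lambda_1,\dots,\lambda_q$ successively so that
$$(\ell-\tau_0,\ Q_{\lambda_1},\dots,Q_{\lambda_q})$$
has an isolated zero at $y_0$. Let $\mathcal T$ be a small residue cycle on which these $k+q$ functions have constant modulus.

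Write $dy_I=c_{Ij}(t)\,dt$ on the $j$-th sheet of $Z$, and put
$$R_I=\sum_jc_{Ij}(t)\prod_{i=1}^q\frac{Q_{\lambda_i}}{\lambda_i(w-w_j(t))}.$$
Each quotient is a polynomial of degree less than $d$ in $w_j$, whose coefficients are polynomials in $w$ and the power sums. So $R_I$ is also a fixed polynomial in $w$ and $x(Z)(t)$. Hence
$$\Phi=\frac1{(2\pi i)^{k+q}}\int_{\mathcal T}\frac{\big(\sum_I\eta_IR_I\big)\,dt\wedge d\lambda_1\wedge\dots\wedge d\lambda_q}{\prod_i(\ell_i-\tau_i)\ \prod_iQ_{\lambda_i}}$$
is bounded and holomorphic for all $(x,\tau)$ near $(x(Z_0),\tau_0)$.

By the continuity principle for residues [GH, Ch. 5, §1], the integral is the sum of the local residues at the nearby common zeros. Let $x=x(Z)$ and let $\tau$ be generic. Then these zeros lie over points $t$ where the sheets are holomorphic, and $\ell$ is locally biholomorphic on each sheet through them.

By the transformation law we may cancel the common factors in the $j$-th term of $R_I$. This leaves the denominator $\prod(\ell_i-\tau_i)\prod\lambda_i(w-w_j(t))$. The residue of that term is the value of $\eta/d\ell$ on the $j$-th sheet if the zero lies on this sheet, and is $0$ otherwise. This proves (2.1) for generic $\tau$, hence for all $\tau$.

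**Step 3: finite dimensionality.** Fix $\alpha$ and a point $\tau_0$ of the *closed* polydisc $\bar T_\alpha$. Apply Step 2, with $\ell$ the projection $t$ of this chart, at the finitely many points of $|Z_0|$ over $\tau_0$. Summing, we get
$$x_\alpha(Z)=\Phi_O(s,x(Z))\quad\text{on }O\cap T_\alpha,$$
where $O$ is a neighbourhood of $\tau_0$ and $\Phi_O$ is holomorphic with values in bounded holomorphic functions on $O$.

Cover each $\bar T_\alpha$ by finitely many sets $O'\Subset O$. The resulting equations have the form
$$\mathcal Rx-\Phi(s,x)=0$$
in a finite sum of spaces $A^2(O'\cap T_\alpha)$. The restriction operator $\mathcal R$ is bounded below, and $d\Phi$ is compact by Montel's theorem. So the differential of the left side at $\xi_0$ has finite-dimensional kernel and closed range.

Project the equation orthogonally onto this range and apply the implicit function theorem. We obtain a finite-dimensional complex submanifold $\Xi\subset D\times\mathcal H$ containing $(s,x(Z))$ for all $(s,Z)$ near $(s_0,Z_0)$.

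**Step 4: gluing.** For each ordered pair $(\alpha,\beta)$, cover $|Z_0|\cap\bar V'_\alpha\cap\bar V'_\beta$ by finitely many small charts $V''\Subset V_\alpha\cap V_\beta$ of the kind in Step 1, using the coordinates of $V_\alpha$. Let $S$ be the set of $\xi=(s,x)\in\Xi$ near $\xi_0$ such that:

* for all $\alpha$ and $t$, the power-sum entries of $x_\alpha(t)$ are the power sums of $d_\alpha$ points, so that they define a branched cover $Z^\alpha_\xi$ of $T_\alpha$;
* over a fixed slightly smaller polydisc, $Z_\xi^\alpha\subset Y\cap h^{-1}(s)$;
* $Z_\xi^\alpha\cap V''\subset Z^\beta_\xi$ for each $V''$ chosen for $(\alpha,\beta)$;
* $x_\alpha=x_\alpha(G^0_s)$ for each outer chart.

These are analytic conditions on $\xi$. The first is algebraic for each $t$. The next two say that the symmetric functions of the values of certain holomorphic functions on the sheets vanish for each $t$. The last is analytic by Step 2. All four hold for $\xi=(s,x(Z))$.

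Put $\sigma(s,x)=s$. After shrinking $S$, the sets $Z_\xi^\alpha\cap\bar V'_\alpha$ are uniformly close to $|Z_0|$. By the third condition, the sets $Z^\alpha_\xi\cap V'_\alpha$ then agree on overlaps. Over $\{\rho\le2\}$ they stay in a compact subset of $\bigcup V'_\alpha$. So they glue to a closed analytic subset of $S\times\{\rho<2\}$.

By the last condition its fibres equal $G^0_s$ over $\{1<\rho<2\}$. Extend it by $G_s^0$ to obtain $\mathcal Z$. Finally, let $S_0$ be a compact neighbourhood of $\xi_0$ in $S$, and choose $\mathcal U$ by the continuity of $x(Z)$. ∎

**Proposition 2.2.**

1. *The set $E\setminus W$ is pluripolar.*
2. *Assume that (C) holds and that $P$ is pluripolar. If the volumes of $\Gamma_s\cap\{\rho\le2\}$ are uniformly bounded for almost all $s$ near $s_0$, then $s_0\in W$.*

For maps that are holomorphic near the boundary, statements of this type are in [I2, I3].

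*Proof.* (1) Let $X_0$ run through an exhaustion of $X$. Countably many families from Proposition 2.1 account for all pairs $(s,\Gamma_s)$ with $s\in E$. Stratify their parameter spaces. By (F1), the critical values of $\sigma$ on the strata form a pluripolar set.

If $s\in E$ lies outside this set, then some $\sigma$ has a holomorphic section over a neighbourhood of $s$. Pull $\mathcal Z$ back by this section and apply (∗). This gives $s\in W$.

(2) Let $U$ be a small ball around $s_0$, and let $U'\subset U\cap W$ be a set of full measure on which the bound holds. By (C) and (F3), the pairs $(s,\Gamma_s)$ with $s\in U'$ are relatively compact in $\mathcal C$, for a suitable $X_0$. So finitely many families account for them.

Take the disjoint union of these families and normalize its base $S$. Discard the components of $S$ on which $\sigma$ has generic rank less than $n$. This costs only a pluripolar subset of $U'$.

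If $\sigma(\xi)\in W$, then $\mathcal Z_\xi\supset\Gamma_{\sigma(\xi)}$, because every component of $\Gamma_{\sigma(\xi)}$ meets $\{\rho>1\}$. Thus $\mathcal Z$ contains
$$\mathcal Z^\circ=\{(\xi,z,f(z)):\ \sigma(\xi)=h(z)\in W,\ f\text{ holomorphic at }z\}.$$
Over a component $S'$ of $S$, this set has pure dimension $\dim S'+k$, and $\mathcal Z$ has no larger dimension. So $\mathcal Z^\circ$ lies in the union $\mathcal Y$ of the components of $\mathcal Z$ with which it shares an open set. On each of these components, the projection $\mathrm{pr}$ to $Y$ has rank at most $m$, and $h\circ\mathrm{pr}$ has generic rank $n$.

Resolve $\mathcal Y$ and apply (F1) and the constant rank theorem. We find that $\mathrm{pr}(\mathcal Y)$ lies in countably many submanifolds. Each of them either has dimension less than $m$, or has dimension $m$ with $h$ of generic rank $n$ on it. By (F2), the set $\mathrm{pr}(\mathcal Y)\cap h^{-1}(P)$ has Hausdorff dimension at most $2m-2$.

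The set $\mathrm{pr}(\mathcal Y\cap(S_0\times Y))$ is closed and contains a dense subset of $G$ over $U$. It therefore contains $\bar G$ over $U$. By (F4), $\bar G$ is analytic over $U$, and it is proper by (C). Now apply (∗). ∎

## 3. Volumes of slices

We return to an arbitrary configuration. Fix a smooth function $\chi=\chi(\rho)\ge0$ that equals $1$ for $\rho\le2$ and $0$ for $\rho\ge3$. Let $\Omega\ge0$ be a smooth $(k,k)$-form on $X$. For regular $s\in W$ put
$$a(s)=\int_{\Gamma_s}\chi\,\Omega,\qquad I_j(s)=\int_{\Gamma_s}\chi\,\omega^j\wedge(dd^c\rho)^{k-j}\quad(0\le j\le k).$$

The form $\Psi=dd^c(\chi\Omega)-\chi\,dd^c\Omega$ is supported in $\{2\le\rho\le3\}$. We regard it as a smooth form on $N$. The $(1,1)$-current $\theta=(hp)_*\Psi$ is defined on all of $D$ and is smooth on $D\setminus P_0$. Since $a=h_*(\chi\Omega\wedge[G])$, we have
$$dd^ca=\theta+h_*(\chi\,dd^c\Omega\wedge[G])\qquad\text{on }W. \tag{3.1}$$

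**Lemma 3.1.** *Assume that (C) holds and that $\Omega$ is strictly positive. Over each compact subset of $D$,*
$$I_0+\dots+I_k\le Ca+b,$$
*where $b$ is integrable, and locally bounded on $D\setminus P_0$.*

*Proof.* By (C), the slices stay over a compact part of $X$. So $I_k\le Ca$. For $j<k$, Stokes' theorem gives
$$I_j=\int_{\Gamma_s}\rho\;dd^c(\chi\omega^j)\wedge(dd^c\rho)^{k-j-1}.$$
In local embeddings, $C\omega^{j+1}\pm dd^c(\omega^j)$ is strongly positive for large $C$. Hence the term in which $\chi$ is not differentiated is at most $CI_{j+1}$.

The other terms are integrals over $N_s$ of fixed smooth forms supported over $\{2\le\rho\le3\}$. They are integrable in $s$ by Fubini's theorem, and smooth on $D\setminus P_0$. Descending induction on $j$ finishes the proof. ∎

**Proposition 3.2.** *Assume that (C) holds, that $W\ne\emptyset$, and that $\Omega$ is strictly positive with $dd^c\Omega\le0$. Then $P$ is pluripolar.*

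*If $dd^c\Omega=0$, write $\theta=dd^cv$ near a regular value, with $v$ smooth. Then $v-a$ agrees almost everywhere with a psh function $u$, and $\operatorname{supp}dd^cu=P$ in this neighbourhood.*

*Proof.* Let $U\Subset D\setminus P_0$ be a ball that meets $W$. Choose a smooth $v$ with $dd^cv\ge\theta$ on $U$. By (3.1), $v-a$ agrees almost everywhere with a psh function $u\le v$ on $U\cap W$.

Suppose that $u$ does not tend to $-\infty$ at some $s_0\in U\cap\partial W$. By the submean inequality, $a$ is bounded along a sequence $s_i\to s_0$ in $W$. By Lemma 3.1 and (F3), a subsequence of $\Gamma_{s_i}$ converges to a cycle. Then (C) and (∗) give $s_0\in E$.

By Proposition 2.2(1), there is a psh function $\phi\not\equiv-\infty$ on $U$ that equals $-\infty$ on $U\cap E\setminus W$. Thus $u+\phi$ tends to $-\infty$ at every point of $U\cap\partial W$. Its extension by $-\infty$ is psh on $U$, so $U\cap P$ is pluripolar. Since $D\setminus P_0$ is connected, $P$ is pluripolar.

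If $dd^c\Omega=0$, then $\Psi$ and $\theta$ are closed, and we may take $dd^cv=\theta$. Now $u$ is pluriharmonic on $U\cap W$ and extends across $P$ by (F2). If $u$ is pluriharmonic near $s_0$, then $a$ is essentially bounded there. So $s_0\in W$ by Lemma 3.1 and Proposition 2.2(2). ∎

The next lemma does not require (C).

**Lemma 3.3.** *Suppose that $D=\mathbb C$, that $\{\rho\le4\}$ is compact and that $P$ is polar. Let $\Omega\ge0$ and $dd^c\Omega\le0$. Then $a\in L^1(\mathbb C)$, and $\theta-dd^ca$ is a positive measure of mass $\int_N\Psi$. In particular,*
$$-\int_G\chi\,dd^c\Omega\le\int_N\Psi<\infty .$$

*Proof.* The current $\theta$ is a compactly supported signed measure, and it does not charge $P$. Let $v$ be the logarithmic potential of $|\theta|$. By (3.1), $v-a$ is subharmonic on $W$. It is at most $v$, so it extends subharmonically across $P$.

Hence $a$ is locally integrable, and $dd^ca$ is a measure whose restriction to $P$ is non-positive. Together with (3.1), this shows that $\theta-dd^ca$ is positive and dominates $-h_*(\chi\,dd^c\Omega\wedge[G])$. Since $a$ has compact support, $dd^ca$ has total integral zero. ∎

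## 4. Proof of Theorem A

The first lemma is Kaufman's projection argument [Kf].

**Lemma 4.1.** *Let $A\subset\mathbb C^d$ be compact. If $h(A)$ is pluripolar for a non-empty open set of linear maps $h:\mathbb C^d\to\mathbb C^n$, then $\dim_HA\le2n-2$.*

*Proof.* Otherwise $A$ carries a probability measure of finite Riesz $\gamma$-energy, for some $\gamma\in(2n-2,2n)$. On a bounded set of maps $h$ we have $\int|h(x)|^{-\gamma}dh\le C|x|^{-\gamma}$. So almost every projection of the measure has finite $\gamma$-energy. This gives $\dim_Hh(A)\ge\gamma$, contrary to (F2). ∎

**Proof of Theorem A(1).** Use coordinates $(z,w)\in\Delta^n\times\Delta^k$. Fix $r'\in(r,1)$ and put
$$\rho=\sum_j|w_j/r'|^{2e}+\varepsilon(|z|^2+|w|^2)-2 .$$
For a large integer $e$, small $\varepsilon>0$ and some $r''<1$, we have
$$\Delta^n\times\bar\Delta^k_r\subset\{\rho<-1\},\qquad\{\rho\le4\}\subset\Delta^n\times\Delta^k_{r''}.$$
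With $h=z$ this is a configuration, and $W\supset U_0$. Disk-convexity, applied to the slices $\{s\}\times\bar\Delta^k_{r''}$, gives (C).

By Proposition 3.2 and the identity principle, $f$ extends outside the closed pluripolar set $P\times\bar\Delta_r^k$. Let $A$ be the set of points at which it does not extend further. By (C), $f(Q\setminus A)$ is relatively compact for every compact $Q\subset\Delta^m$.

Now take a polydisc $D\Subset\Delta^n$ that meets $U_0$, and put $h_L=z+Lw$ for a small matrix $L$. The same $\rho$ gives a configuration on $h_L^{-1}(D)$. It satisfies (C), and its set $W=D\setminus h_L(A)$ is non-empty. Hence $h_L(A)\cap D$ is pluripolar.

The maps $h_L$, composed with $GL_n(\mathbb C)$, fill an open set. So Lemma 4.1 applies to every compact subset of $A$. ∎

For parts 2 and 3 we work in the following local situation.

* The set $O\subset\mathbb C^m$ is open, and $A\subset O$ is closed and pluripolar with $\dim_HA\le2n-2$.
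* The map $f:O\setminus A\dashrightarrow X$ has relatively compact image and extends at no point of $A$.
* The form $\Omega$ is strictly positive and $dd^c\Omega=0$.

For a ball $B\Subset O$ in an affine $(k+1)$-plane with $\partial B\cap A=\emptyset$, put
$$\mu(B)=-\langle d^c\Omega,f_*[\partial B]\rangle .$$
This number depends additively on the homology class of $\partial B$ in $O\setminus A$.

Since $\mathcal H^{2n-1}(A)=0$, the standard slicing lemmas [Sh] apply. Almost every affine $(k+1)$-plane meets $A$ in a set of zero length, and so does almost every $(k+1)$-plane through a given point of $A$. Almost every $k$-plane through that point meets $A$ nowhere else. In particular every point of $A$ lies in such a ball $B$.

**Proposition 4.2.** *If $B\cap A\neq\emptyset$, then $\mu(B)>0$.*

*Proof.* Assume that $0\in B\cap A$, and let $p:N\to O\setminus A$ resolve $f$. The map $p$ omits $0$. By the parametric Sard theorem, for almost every linear $h:\mathbb C^m\to\mathbb C^n$, the value $0$ is regular for $hp$ on $N$ and on each stratum of the exceptional set.

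A small rotation of $B$ does not change $\mu(B)$. So we may assume that, in unitary coordinates $(z',z'')\in\mathbb C^{n-1}\times\mathbb C^{k+1}$,
$$B=\{z'=0,\ |z''-c|<R\},$$
and that $h=(z',z_1'')$ has this regularity property. Put
$$\rho=C(|z''-c|^2-R^2)+|z'|^2,\qquad M=\{|z'|<\delta,\ \rho<5\},\qquad D=\{|z'|<\delta\}\times\mathbb C.$$
For large $C$ and small $\delta$ we have $M\Subset O$ and $A\cap M\subset\{\rho<-1\}$. This is a configuration satisfying (C). Its set $P=h(A\cap M)$ is bounded and contains the regular value $0$.

By Proposition 3.2, $P$ is pluripolar and $u=v-a$ is not pluriharmonic on any neighbourhood of $0$. Let $\Lambda_0$ be the line $\{z'=0\}$ in $\mathbb C^n$. Then $u|_\Lambda$ fails to be harmonic for a set of lines $\Lambda$ near $\Lambda_0$ of positive measure. Indeed, otherwise Fubini's theorem would make the complex Hessian of $u$ vanish near $0$ on an open set of directions, hence identically.

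For almost every $\Lambda$, the set $P\cap\Lambda$ is polar, $hp$ and its restrictions to the exceptional strata are transverse to $\Lambda$, and $u=v-a$ almost everywhere on $\Lambda$ near $0$. So Lemma 3.3 applies to the restriction of $f$ to $h^{-1}(\Lambda)$.

The positive measure of that lemma equals $dd^c(u|_\Lambda)$ near $0$, so it is non-zero for suitable $\Lambda$. By Stokes' theorem its mass is
$$\int_{(hp)^{-1}\Lambda}\Psi=-\int_{(hp)^{-1}\Lambda\cap\{\rho=c'\}}d^c\Omega=\mu(B),$$
for generic $c'\in(0,1)$. ∎

This proves Theorem A(2). It also shows that $A=\emptyset$ when all periods vanish. The next proposition completes Theorem A(3).

**Proposition 4.3.** *If the periods of $d^c\Omega$ lie in $\mu_0\mathbb Z$ for some $\mu_0>0$, then $A$ is empty or analytic of pure dimension $n-1$.*

*Proof.* Let $0\in A$. For almost every $h$ we can make the construction above with $A\cap h^{-1}(0)=\{0\}$. The germ $(P,0)$ is then the image of the germ $(A,0)$.

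For almost every line $\Lambda$ near $\Lambda_0$, the compact set $A\cap M\cap h^{-1}(\Lambda)$ has zero length. Cover it by finitely many balls of small total radius, and merge those whose closures meet. We get arbitrarily small balls $B_i$ with disjoint closures, each meeting $A$, with $\sum\mu(B_i)=\mu(B)$. By Proposition 4.2, each $\mu(B_i)\ge\mu_0$. So the set has at most $\mu(B)/\mu_0$ points. For $n=1$ this finishes the proof.

In general, $P=\operatorname{supp}dd^cu$ is pseudoconcave near $0$, because pluriharmonic functions satisfy Hartogs' theorem. Choose a generic line through $0$ near $\Lambda_0$. It meets $P$ in a polar set, and almost all nearby parallel lines meet $P$ in finite sets. By (F5), $(P,0)$ is a hypersurface.

Let $A'$ be the smallest analytic germ containing $(A,0)$. Then $A'\subset h^{-1}(P)$, so $h(A')=h(A)$ is a hypersurface germ for almost every $h$. It follows that $\dim A'=n-1$.

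A generic $h$ is finite on $A'$ and generically injective on its $(n-1)$-dimensional part. So the closed set $A$ contains that part. If $A'$ had a component of smaller dimension, then by minimality $A$ would have points lying on that component alone. This contradicts the dimension statement just proved, applied at such a point. Hence $A=A'$ near $0$. ∎

## 5. Arbitrary compact targets

**Proposition 5.1.** *Let $X$ be a compact connected complex manifold of dimension $m\ge2$, and let $B\subset\mathbb C^m$ be a ball. Let $A\subset B$ be a non-empty compact pluripolar set of Hausdorff dimension zero. Suppose that a map $f$ into $X$ is meromorphic on a neighbourhood of $\bar B$ minus $A$, and extends at no point of $A$. Then $A$ is finite, and $X$ has properties 1–3 of Theorem C.*

*Proof.* Let $\omega$ be a Gauduchon metric, so that $\Omega=\omega^{m-1}$ is $dd^c$-closed. Choose a quadratic function $\rho$ with $B=\{\rho<0\}$ and $A\subset\{\rho<-1\}$, such that $f$ is defined on $\{\rho<5\}\setminus A$. Each non-zero linear function $h$ gives a configuration with $n=1$ and $D=\mathbb C$. By Proposition 3.2, $h(A)$ is polar.

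**Step 1: a twisted form on the universal cover $\tilde X$.** Define the operator $\mathcal L$ by
$$(\mathcal L\phi)\,\omega^m=dd^c(\phi\,\Omega).$$
It is elliptic and $\mathcal L1=0$. Its adjoint is $\phi\mapsto dd^c\phi\wedge\Omega/\omega^m$, whose kernel consists of the constants by the maximum principle. So the image of $\mathcal L$ on $X$ consists of the functions of mean zero.

By Proposition 4.2 and Poincaré duality, there is a closed real $1$-form $\vartheta$ with integral periods and $\int_X\vartheta\wedge d^c\Omega\ne0$. Write $\vartheta=dt_0$ on $\tilde X$. Then
$$dd^c(t_0\Omega)=d(d^ct_0\wedge\Omega)+\vartheta\wedge d^c\Omega .$$
So $\mathcal Lt_0$ descends to $X$ and has non-zero mean. Adding a function from $X$ and rescaling, we obtain $t$ on $\tilde X$ with $\mathcal Lt=1$.

The form $dt$ is bounded. The homomorphism $c:\pi_1(X)\to\mathbb R$ given by $c(\gamma)=t\circ\gamma-t$ has infinite cyclic image. For small $\varepsilon>0$,
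$$dd^c(e^{-\varepsilon t}\Omega)=e^{-\varepsilon t}\big(-\varepsilon\,\omega^m+\varepsilon^2dt\wedge d^ct\wedge\Omega\big)\le-\tfrac\varepsilon2\,e^{-\varepsilon t}\omega^m .$$

**Step 2: the lifted graph has analytic closure.** A ball minus $A$ is simply connected, and so is any smooth proper modification of it. Hence $f$ lifts to a meromorphic map $\tilde f$ into $\tilde X$. Lemma 3.3, applied to $\tilde f$ and $e^{-\varepsilon t}\Omega$, gives
$$\int_{B\setminus A}\tilde f^*(e^{-\varepsilon t}\omega^m)<\infty. \tag{5.1}$$
Next apply Lemmas 3.1 and 3.3 to $f$ and $\Omega$, with $h=z_1,\dots,z_m$ in turn. By Fubini's theorem,
$$\int_{B\setminus A}f^*\omega^j\wedge(dd^c|z|^2)^{m-j}<\infty\qquad(j<m).$$
Thus the graph of $\tilde f$ has locally finite volume in $B\times\tilde X$.

Compact polar subsets of $\mathbb C$ are complete polar. So (F4) applies to the set $h^{-1}(h(A))\times\tilde X$. It shows that the closure $\Gamma\subset B\times\tilde X$ of the graph is analytic of pure dimension $m$.

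Put $\Sigma=\tilde f(\partial B)$, a compact set. The projection $\Gamma\to\tilde X$ is proper over $\tilde X\setminus\Sigma$. Its fibres there are compact analytic subsets of $B$, hence finite. So over each component of $\tilde X\setminus\Sigma$, the set $\Gamma$ is either empty or a finite branched cover.

Only finitely many of these components are unbounded, and the union of the others is bounded. Since $f$ does not extend, $\Gamma$ is not proper over $B$. So $\Gamma$ covers some unbounded component.

For every such component $\mathcal E$, (5.1) gives $\int_{\mathcal E}e^{-\varepsilon t}\omega^m<\infty$. The form $dt$ is bounded, and unit balls in $\tilde X$ have volume bounded below. Therefore
$$t\to+\infty\ \text{ at infinity in }\mathcal E,\qquad\text{and}\qquad t\circ\tilde f\ \text{ is bounded below on }B\setminus A. \tag{5.2}$$

**Step 3: the fundamental group.** The infinite cyclic cover $\hat X=\tilde X/\ker c$ has two ends, and $t$ is proper on it. Let $\gamma$ be the generator of its deck group that increases $t$. Fix $b>\max_\Sigma t$, and let $\hat Y$ be the unbounded component of $\{t>b\}\subset\hat X$. It contains $\{t>b'\}$ for some $b'$, and $\gamma\hat Y\subset\hat Y$.

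Take a point of $\mathcal E$ with $t>b'$. Its component in $\{t>b\}\subset\tilde X$ lies in $\mathcal E$ and covers $\hat Y$. By (5.2), this covering is finite. Hence the image of $\pi_1(\hat Y)$ in $\pi_1(\hat X)=\ker c$ is finite.

The sets $\gamma^{-j}\hat Y$ increase and exhaust $\hat X$. So $\ker c$ is an increasing union of finite groups of the same order, and is itself finite. This proves property 1.

In particular $b_{2m-1}(X)=b_1(X)=1$, so the periods of $d^c\Omega$ are discrete. By Proposition 4.3, $A$ is finite.

From now on shrink $B$ so that $A=\{0\}$, and apply Steps 1–3 to the smaller ball. Let $\hat f$ be the lift of $f$ to $\hat X$. Since $\tilde X\to\hat X$ is finite, the closure of the graph of $\hat f$ is a branched cover of $\hat Y$ of some degree $d\ge1$. Its fibres define a holomorphic map
$$\pi:\hat Y\to\operatorname{Sym}^dB,$$
where we embed $\operatorname{Sym}^dB$ in a vector space by power sums.

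For generic $x$, each $z\in\pi(x)$ satisfies $\hat f(z)=x$. So $\pi$ is generically injective. Also $\pi(x)\to d[0]$ as $t(x)\to+\infty$, because $\hat f$ maps compact subsets of $\bar B\setminus\{0\}$ to compact sets.

**Step 4: tensors.** Let $\tau\in H^0(X,(T^*X)^{\otimes j})$. By Hartogs' theorem, $f^*\tau$ extends holomorphically to a neighbourhood of $\bar B$, so it is bounded on $B$.

The function $\psi(x)=\sum_{z\in\pi(x)}|z|^2$ is continuous and psh on $\hat Y$. Pulling $f^*\tau$ back by the local inverse branches of $\hat f$ gives
$$|\tau|^{2/j}\,\omega^m\le C\,dd^c\psi\wedge\omega^{m-1}\qquad\text{almost everywhere on }\hat Y.$$
The left side is $\gamma$-invariant, so we may replace $\psi$ by $\psi\circ\gamma^i$. These functions tend to $0$ uniformly, so the right side tends to $0$ weakly. Hence $\tau=0$, which is property 2.

**Step 5: the contraction.** By (5.2), there is $r\ge1$ with $\gamma^r\hat f(B\setminus\{0\})\subset\hat Y$. For $j\ge r$, the bounded meromorphic map
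$$q_j=\pi\circ\gamma^j\circ\hat f$$
extends holomorphically to $B$. It is generically an immersion. Evaluating it at points $z\in\pi(x)$ with $t(x)\to+\infty$ shows that $q_j(0)=d[0]$. Put
$$\Pi=(\pi,\pi\gamma,\dots,\pi\gamma^{r-1}):\hat Y\to(\operatorname{Sym}^dB)^r,\qquad o=(d[0],\dots,d[0]).$$

Consider the analytic set of those $\zeta=(\zeta_0,\dots,\zeta_{r-1})$ for which $q_{2r-i}(z)$ is independent of $i$ and of $z\in\zeta_i$. It contains $\Pi(\hat Y)$, the common value at $\Pi(x)$ being $\pi(\gamma^{2r}x)$. Near a generic point $\Pi(x)$ it has dimension at most $m$, because the $q_j$ are immersions at the points involved.

Thus $\Pi(\hat Y)$ lies in an $m$-dimensional irreducible component $V$ of this set, and contains an open part of $V$. The space $V$ is Stein and contains $o$. Define
$$F(\zeta)=(\zeta_1,\dots,\zeta_{r-1},q_r(z))\quad(z\in\zeta_0),\qquad\hat\kappa(\zeta)=\gamma^{-i}\hat f(z)\quad(z\in\zeta_i,\ z\ne0).$$

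At generic points of $\Pi(\hat Y)$ these expressions do not depend on the choices. Apply the identity principle on the finite cover of $V$ that orders the points $z$. It shows that the expressions are independent of the choices throughout $V$. So $F$ is holomorphic on $V$ with $F(o)=o$, and $\hat\kappa$ is meromorphic on $V\setminus\{o\}$.

We have $F\Pi=\Pi\gamma$ and $\hat\kappa\Pi=\mathrm{id}$. By the identity principle again, $F(V)\subset V$ and
$$F^j=\Pi\circ\gamma^j\circ\hat\kappa\qquad(j\ge2r). \tag{5.3}$$
Since $t\circ\hat\kappa$ is bounded below, (5.3) shows that $F^j\to o$ uniformly.

Let $\kappa$ be $\hat\kappa$ followed by the covering $\hat X\to X$. For very general $v$ and $v'$, we have $\kappa(v)=\kappa(v')$ exactly when $\gamma^i\hat\kappa(v)=\gamma^j\hat\kappa(v')$ for some $i,j\ge2r$. By (5.3) and the generic injectivity of $\Pi$, this equality is equivalent to $F^i(v)=F^j(v')$. This proves property 3. ∎

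**Proof of Theorems B and C.** In the situation of Theorem B(2), put $n=1$ and $k=\dim M-1$. In both situations take $\Omega=\omega^k$, with $\omega$ Gauduchon if $\dim X=k+1$. Then $dd^c\Omega=0$. If $\dim X\le k$, then also $d^c\Omega=0$.

*The Hartogs figure.* Apply Theorem A and suppose that $A\ne\emptyset$. Then $\mu(B)>0$ for some ball $B$, so $\dim X=k+1$. Almost every small translate of the plane of $B$ meets $A$ in a pluripolar set of Hausdorff dimension zero. The restriction of $f$ to such a translate has the same non-zero period, so it does not extend to the whole ball.

Proposition 5.1 applies to this restriction and gives Theorem C. In particular the periods of $d^c\Omega$ are discrete. Theorem A(3) now gives Theorem B(1).

*The Stein manifold.* Embed $M$ in a vector space, and put $\rho=|z|^2-R$ with $R$ so large that $K\subset\{\rho<-1\}$. Each linear function $h$ that is non-constant on $M$ gives a configuration with $D=\mathbb C$. Its set $W$ contains all large $s$.

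By Proposition 3.2, $f$ extends outside a compact pluripolar set. The extension agrees with $f$ because $M\setminus K$ is connected. The minimal singular set $A\subset K$ has polar image under every $h$, so it has Hausdorff dimension zero by Lemma 4.1.

Each point of $A$ therefore lies in a coordinate ball whose boundary misses $A$. If $A\neq\emptyset$, Proposition 4.2 gives $\dim X=\dim M$. Proposition 5.1 then shows that $A$ is finite and that the conclusions of Theorem C hold. ∎
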